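# Cutoff for the Glauber dynamics of the ∇φ interface model in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the heat-bath dynamics of a real-valued random surface above a box of side $N$ in $\mathbb Z^d$, $d\ge2$, with zero boundary condition and a uniformly convex gradient interaction. We prove that, for the worst initial condition of height at most $N$, the total-variation distance to equilibrium drops from one to zero at time
$$\frac{1+o(1)}{2\pi^2m\kappa}\,N^2\log N,$$
where $\kappa$ is the stiffness of the surface and $m$ is its mobility. The proof shows that, long before this time, the law of the surface is close to a mixture of exponential tilts of equilibrium by slow Fourier modes, and then follows the amplitude of the tilt.

## 1. Introduction

The $\nabla\phi$ model describes an interface by real heights indexed by a lattice, with an energy which penalizes differences between neighboring heights. When the penalty is quadratic, it is the discrete Gaussian free field. In the Glauber dynamics, each height is resampled at rate one from its conditional law given the others.

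The relaxation of such an interface can be studied at two levels.

- At the macroscopic level, one looks for the equation obeyed by the rescaled shape. It is expected to be a motion by curvature, governed by a surface tension and a mobility [Sp]. Funaki and Spohn [FS] proved this for the Langevin dynamics.
- At the microscopic level, one asks when the law of the whole configuration comes close to equilibrium in total variation, and whether this happens abruptly. An abrupt transition is called a cutoff.

In dimension one, Caputo, Labbé and Lacoin [CLL] proved cutoff for the Glauber dynamics with convex potentials. In dimension two, Ganguly and Gheissari [GG] proved it for the Gaussian free field. Bristiel [Br] recently studied the mixing profile of the Gaussian field started from superharmonic functions. In all these cases the conditional mean of a height is the average of its neighbors, so sine modes are exact eigenfunctions of the generator.

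This property is lost for a general potential when $d\ge2$. The entropy inequality of Ascolani, Lavenant and Zanella [ALZ] still leads to an upper bound of order $N^2\log N$. Salez [Sa] has a general cutoff criterion for Langevin diffusions with convex potential, but it does not locate the transition and does not cover heat-bath updates. To our knowledge, cutoff for the Glauber dynamics was not known for any non-Gaussian $\nabla\phi$ model in dimension $d\geq2$.

Our starting point is Lacoin's analysis of the exclusion process on the circle [La]. He showed that the law becomes an exponential tilt of equilibrium by the slowest mode well before the mixing time, and that afterwards the dynamics essentially only shrinks the amplitude of the tilt. We establish a version of this picture without exact eigenfunctions, and deduce cutoff in every dimension $d\ge2$.

## 2. Model and results

### 2.1. The process

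Fix $d\ge2$ and an even function $V\in C^2(\mathbb R)$ with $V(0)=0$. We assume that $V''$ is uniformly Hölder continuous and that
$$0<c_-\le V''\le c_+<\infty .$$
Let $\Lambda=\{1,\dots,N-1\}^d$ and $n=N^d$. A configuration $\phi\in\mathbb R^\Lambda$ is extended by zero outside $\Lambda$. We write $\nabla\phi$ for its increments along the edges, so that $\nabla^*\nabla$ is minus the Dirichlet Laplacian. The equilibrium measure is
$$\mu(d\phi)=Z^{-1}e^{-H(\phi)}d\phi,\qquad H(\phi)=\sum_bV(\nabla\phi(b)).$$

Let $E_x$ be the conditional expectation given all heights but $\phi_x$, and let $D_x=\mathrm{Id}-E_x$. The Glauber dynamics $(\phi_t)_{t\ge0}$ is the reversible process with generator $L=-\sum_{x\in\Lambda}D_x$. We write $P_t^\zeta$ for its law at time $t$ starting from $\zeta$. Since the state space is unbounded, the initial condition must be restricted. We allow all heights up to the side of the box:
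$$d_N(t)=\sup_{\|\zeta\|_\infty\le N}\|P_t^\zeta-\mu\|_{\rm TV}.$$

### 2.2. The mixing time

The constants in our theorem are defined using three known results on equilibrium.

- There is exactly one shift-ergodic Gibbs measure $\mu_\infty$ for the gradient field on $\mathbb Z^d$ with finite second moments and zero mean. It is the weak limit of the gradient measures on tori [FS].
- Under $\mu$, the interpolated profile $N^{-1}\phi(N\,\cdot)$ satisfies a large deviation principle in $L^2((0,1)^d)$ with speed $n$. The rate function is $\int\sigma(\nabla h)$ on $H_0^1$, and is infinite elsewhere. The surface tension $\sigma$, normalized by $\sigma(0)=0$, is uniformly convex [DGI].
- The function $\sigma$ is of class $C^2$ [AW].

By lattice symmetry, $\nabla^2\sigma(0)=\kappa\,\mathrm{Id}$ for some $\kappa>0$, the *stiffness*.

A function is *local* if it depends on finitely many gradients. We write $\tau_xg$ for the translate of $g$ centered at $x$. The *mobility* is given by the usual variational formula (cf. [Sp])
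$$m=\inf_g\Big\|D_0\phi_0+\sum_{x\in\mathbb Z^d}D_0\tau_xg\Big\|^2_{L^2(\mu_\infty)},\tag{2.1}$$
where $g$ ranges over Lipschitz local functions. In the expression $D_0\phi_0$, the symbol $\phi_0$ is the height at the origin. We show in Section 7 that $m>0$.

**Theorem 2.1.** *Let $t_N=\dfrac{N^2\log N}{2\pi^2m\kappa}$. For every $\delta\in(0,1)$,*
$$\lim_{N\to\infty}d_N\big((1-\delta)t_N\big)=1,\qquad\lim_{N\to\infty}d_N\big((1+\delta)t_N\big)=0.$$

**Remark 2.2.** For $V(z)=z^2/2$ one has $\kappa=1$ and $m=1/(2d)$. When $d=2$ this gives the time $\frac2{\pi^2}N^2\log N$ of [GG]. Our homogenization estimates come without a rate, so we do not determine the cutoff window or profile.

### 2.3. The law of the interface before equilibrium

For $j\in\{1,\dots,N-1\}^d$ set
$$\omega_j=\sum_{i=1}^d2\Big(1-\cos\frac{\pi j_i}N\Big),\qquad e_j(x)=\omega_j^{-1/2}\Big(\frac2N\Big)^{d/2}\prod_{i=1}^d\sin\frac{\pi j_ix_i}N .$$
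Then $\nabla^*\nabla e_j=\omega_je_j$, the $\nabla e_j$ are orthonormal, and $4|j|^2\le N^2\omega_j\le\pi^2|j|^2$. The amplitude of mode $j$ is
$$X_j(\phi)=\langle\nabla e_j,\nabla\phi\rangle=\omega_j\langle e_j,\phi\rangle .$$
It is of order one at equilibrium, and of order $\sqrt n$ for a macroscopic deformation. We write $X^{\le R}=(X_j)_{|j|\le R}$ and set
$$T=N^2,\qquad M=e^{\sqrt{\log N}},\qquad\rho_j=e^{-\pi^2m\kappa|j|^2}.$$

Suppose that the initial law has a density $f_0$ with respect to $\mu$, and let $f_t$ be the density at time $t$. We measure the distance from equilibrium along the trajectory by
$$\ell_t=\max\{M,\ \log f_t(\phi_t)\}.$$
The main estimate says that the slow modes evolve linearly and control the log-density, as they would for an exponential tilt.

**Proposition 2.3.** *There is $C_0=C_0(d,V)$ with the following property. Fix $R\ge\sqrt d$ and $\varepsilon>0$. Uniformly in $f_0$, outside an event of probability $O((\log N)^{-2})$, the inequality $\ell_0\le n/M$ implies*
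$$\sum_{|j|\le R}\big|X_j(\phi_T)-\rho_jX_j(\phi_0)\big|^2\le\varepsilon^2\ell_0,\tag{2.2}$$
$$\log f_T(\phi_T)\le C_0^2\big(|X^{\le R}(\phi_0)|^2+R^{-2}\ell_0\big).\tag{2.3}$$

### 2.4. Tools and conventions

Constants $c,C$ do not depend on $N$, which is always assumed large.

A measure $e^{-U}$ on a Euclidean space with $\nabla^2U\ge c_-$ satisfies the Poincaré and logarithmic Sobolev inequalities, Gaussian concentration, and Talagrand's inequality, which bounds $W_2^2$ by a multiple of the relative entropy. The constants depend only on $c_-$ [BGL]. This applies to $\mu$ with the norm $\|\nabla\phi\|$. Lipschitz constants and the Wasserstein distance $W_2$ refer to this norm. In particular, $\mu(\|\phi\|_\infty^2)\le C\log^2N$.

Set $w_x=1+\sum_{y\sim x}|\phi_x-\phi_y|$. An update at $x$ moves $\phi_x$ by at most $Cw_x$ in root mean square, and
$$|\partial_xH|\le Cw_x,\qquad E_x\partial_xH=0,\qquad E_x(\partial_xH)^2\le C,\qquad\mu(w_x^4)\le C.$$

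We also use the following theorem of [ALZ]. If $\pi\propto e^{-U}$ on $\mathbb R^\Lambda$ and $0<\lambda_-\le\nabla^2U\le\lambda_+$ for the standard Euclidean norm, then for $f\ge0$,
$$\pi\Big(f\log\frac f{\pi(f)}\Big)\le\frac{\lambda_+}{\lambda_-}\sum_x\pi\Big(f\log\frac f{\pi(f\mid\phi_y,\,y\ne x)}\Big).\tag{2.4}$$
For a density $f$, put $\operatorname{Ent}f=\mu(f\log f)$ and $I(f)=\sum_x\mu(f\log(f/E_xf))$. Inequality (2.4) and the usual entropy dissipation inequality give
$$\operatorname{Ent}f\le CN^2I(f),\qquad\operatorname{Ent}f_t+\int_s^tI(f_u)\,du\le\operatorname{Ent}f_s .\tag{2.5}$$
Thus entropy decays at rate at least $cN^{-2}$.

### 2.5. Organization of the paper

Section 3 deduces Theorem 2.1 from Proposition 2.3. Section 4 reduces that proposition to three statements, which are proved in Sections 5, 6 and 7. Technical lemmas are proved in the Appendix.

## 3. The cutoff

The following lemma, proved in the Appendix, deals with the initial period.

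**Lemma 3.1.** *There is $t_0\le CN^2\sqrt{\log N}$ such that, uniformly in $\|\zeta\|_\infty\le N$, the law $P^\zeta_{t_0}$ is within $o(1)$ in total variation of a measure $f\mu$ with $\operatorname{Ent}f\le n/M^3$.*

Let $\mathbf 1=(1,\dots,1)$, $\rho=\rho_{\mathbf 1}$ and $\rho'=\max_{j\ne\mathbf 1}\rho_j<\rho$. Note that
$$t_N=\frac{T\log n}{2\log(1/\rho)}.$$
Fix $R\ge\max(\sqrt d,2C_0/\rho)$ and a small $\varepsilon>0$. For a process with an initial density, set $x_k=X^{\le R}(\phi_{kT})$ and $s_k=\sqrt{\ell_{kT}}$. Apply Proposition 2.3 at each time $kT$. With probability $1-o(1)$, every $k\le C\log N$ with $s_k^2\le n/M$ satisfies
$$|x_{k+1}-\operatorname{diag}(\rho_j)\,x_k|\le\varepsilon s_k,\qquad s_{k+1}\le C_0|x_k|+\tfrac\rho2s_k+\sqrt M .\tag{3.1}$$

### 3.1. Proof of the upper bound in Theorem 2.1

Start from the density of Lemma 3.1. We have $\mathbb E(\log f_0)_+\le\operatorname{Ent}f_0+1$, and Talagrand's inequality gives $\mathbb E|x_0|^2\le C(\operatorname{Ent}f_0+1)$. Hence $s_0$ and $|x_0|$ are at most $\sqrt n/M$ with probability $1-o(1)$.

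Set $z_k=|x_k|+2\varepsilon s_k/\rho$ and $\bar\rho=\rho+2C_0\varepsilon/\rho<1$. By (3.1),
$$z_{k+1}\le\bar\rho z_k+\sqrt M .$$
By induction, the condition $s_k^2\le n/M$ persists and $z_k\le\bar\rho^{\,k}z_0+C\sqrt M$.

For $k=\lceil\log n/(2\log(1/\bar\rho))\rceil$ we obtain $\log f_{kT}(\phi_{kT})\le CM$ with probability $1-o(1)$. Conditioned on this event, the law has entropy at most $CM+1$. By (2.5) and Pinsker's inequality, it is within $o(1)$ of $\mu$ after a further time $CN^2\log M=o(t_N)$. Letting $\varepsilon\to0$ proves the upper bound.

### 3.2. Proof of the lower bound in Theorem 2.1

Start from $\phi'+ae_{\mathbf 1}$, where $\phi'\sim\mu$ and $a=\sqrt n/M$. This configuration has height $o(N)$ with high probability. It therefore suffices to bound its distance to equilibrium from below. Its log-density is
$$H(\phi'+ae_{\mathbf 1})-H(\phi')\le a\langle\nabla e_{\mathbf 1},V'(\nabla\phi')\rangle+c_+a^2/2,$$
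which is at most $c_+a^2$ with high probability.

Let $p_k$ be the coordinate $\mathbf 1$ of $x_k$, and let $q_k$ be the norm of the other coordinates. For a large constant $C_1$, with high probability $p_0\in[a/2,2a]$ and the conditions
$$q_k\le p_k,\qquad s_k\le C_1p_k\tag{3.2}$$
hold at $k=0$. If (3.2) holds and $\sqrt M\le p_k\le2a$, then $s_k^2\le n/M$, and (3.1) gives
$$|p_{k+1}-\rho p_k|\le C_1\varepsilon p_k,\qquad q_{k+1}\le(\rho'+C_1\varepsilon)p_k,\qquad s_{k+1}\le(2C_0+1+C_1\rho/2)p_k .$$
Choose $C_1$ large and then $\varepsilon$ small. Then (3.2) holds at $k+1$, and $p_{k+1}\le p_k$.

Consequently $p_k\ge(\rho-C_1\varepsilon)^ka/2$ as long as the right-hand side exceeds $\sqrt M$. For small $\varepsilon$ this includes $k=\lceil(1-\delta)t_N/T\rceil$. Since $\mu(X_{\mathbf 1}\ge\sqrt M)\to0$ and $d_N$ is nonincreasing, the lower bound follows. ∎

## 4. Decomposing the proof of Proposition 2.3

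### 4.1. Why exponential tilts?

Set $\Gamma=(\log N)^3$ and call $j$ *slow* if $|j|^2\le\Gamma$. There are $K\le\Gamma^{d/2}$ slow modes. From now on, $X$ is the vector of their amplitudes and $Y$ is the vector of the corresponding forces,
$$Y_j=\sum_xe_j(x)\,\partial_xH=\langle\nabla e_j,V'(\nabla\phi)\rangle .$$
For $a\in\mathbb R^K$ define
$$\psi(a)=\log\mu(e^{a\cdot X}),\qquad\mu^a=e^{a\cdot X-\psi(a)}\mu .$$

Integration by parts under $\mu^a$ gives $\mu^a(Y)=a$, $\operatorname{Cov}(v\cdot X,v\cdot Y)=|v|^2$ and $\operatorname{Var}(v\cdot Y)\le c_+|v|^2$. With the Cauchy–Schwarz and Poincaré inequalities, this yields $c_+^{-1}\le\nabla^2\psi\le c_-^{-1}$. Also $\nabla\psi(0)=0$ by symmetry. We can therefore attach to each configuration the tilt
$$A=(\nabla\psi)^{-1}(X).$$
The maps $X,Y,A$ are $C$-Lipschitz, and
$$|A|\le C|X|,\qquad|X|^2\le C\,A\cdot X.\tag{4.1}$$

Under a tilted measure we have $Y\approx A$. For small tilts we have $A\approx\kappa X$. Finally, the drift of $X_j$ is $-m\omega_jY_j$ up to terms which average out in time. Together these suggest that $X_j$ decays at rate $m\kappa\omega_j$.

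### 4.2. The three statements

The first statement says that a law which dissipates little entropy is close to a mixture of tilts. Set
$$\mathcal R(f)=\frac{N^2}\Gamma I(f)+\Gamma^{d+1}.$$

**Proposition 4.1.** *For every probability measure $\nu=f\mu$, there is a mixture $\bar\nu$ of the measures $\mu^a$ with $W_2^2(\nu,\bar\nu)\le C\mathcal R(f)$. Moreover,*
$$\nu\big(|Y-A|^2\big)\le C\mathcal R(f),\qquad\nu\big((\log f-c_+|X|^2)_+\big)\le C\mathcal R(f).$$

The second says that the response to a submacroscopic tilt is linear.

**Proposition 4.2.** *For fixed $i,j$, we have $\partial_i\partial_j\psi(a)\to\kappa^{-1}\mathbf 1_{i=j}$ as $N\to\infty$, uniformly over $|a|^2\le n/\sqrt M$.*

The third replaces the exact eigenfunctions. Call a family of functions $(J_x)$ a *current* if $E_xJ_x=0$ for all $x$. Call a function *tame* if it is local, continuous and of at most linear growth.

**Proposition 4.3.** *For every $\varepsilon>0$ there are a Lipschitz local function $g$ and a finitely supported current $(r_x)$ of tame functions such that, on $\mathbb Z^d$,*
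$$-D_0\phi_0+m\,\partial_0H+Lg=\sum_xr_x,$$
*and $\bar r=\sum_x\tau_{-x}r_x$ satisfies $\|\bar r\|_{L^2(\mu_\infty)}\le\varepsilon$.*

To combine these statements we use two lemmas, proved in the Appendix. For a square-integrable current, write $Q(J)=\frac12\sum_x(J_x^2+E_xJ_x^2)$.

**Lemma 4.4.** *For every continuous $\theta:[0,t]\to\mathbb R$, the stationary process satisfies*
$$\mathbb E_\mu\exp\int_0^t\Big(\theta(s)\sum_xJ_x-\theta(s)^2Q(J)\Big)(\phi_s)\,ds\le1 .$$

**Lemma 4.5.** *(a) Outside a set of $\mu$-measure $e^{-cn/K}$, we have $\sum_xw_x^2\le Cn$, and $\sum_xv_x^2w_x^2\le C\|v\|^2$ for every $v$ in the span of the slow modes.*

*(b) If $q\geq0$ is tame and $\varepsilon>0$, then $n^{-1}\sum_{x\in\Lambda}\tau_xq^2\le\mu_\infty(q^2)+\varepsilon$ outside a set of $\mu$-measure $e^{-c(q,\varepsilon)n}$.*

### 4.3. Proof of Proposition 2.3

In Steps 1–3 we assume that $f_0\le e^\ell$ for a deterministic $\ell\in[M,4n/M]$. We say that an assertion holds *typically* if it fails with probability $O(1/\Gamma)$. The implicit constant may depend on fixed parameters such as $R$ and $\varepsilon$. Write
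$$\operatorname{Av}F=\frac1T\int_0^TF(\phi_s)\,ds .$$

We begin with three observations.

First, a set of $\mu$-measure at most $e^{-3\ell}$ is visited during $[0,T]$ with probability at most $e^\ell(1+nT)e^{-3\ell}$. So, typically, the conclusions of Lemma 4.5 and the bound $|X|^2\le C\ell$ hold throughout $[0,T]$.

Second, by Lemma 4.4, for given $J$, $\theta$ and $t$ we typically have
$$\int_0^t\theta\sum_xJ_x\,ds\le2\ell+\int_0^t\theta^2Q(J)\,ds.\tag{4.2}$$

Third, (2.5) gives $T^{-1}\int_0^T\mathcal R(f_s)\,ds\le C\ell/\Gamma$. By Proposition 4.1 and Markov's inequality, for each fixed $\eta>0$ we typically have
$$\operatorname{Av}|Y-A|^2\le\eta\ell.\tag{4.3}$$

**Step 1: the tilt is carried by boundedly many modes.** Let $A^{>R}$ be obtained from $A$ by setting to zero the coordinates with $|j|\le R$. We claim that typically
$$\operatorname{Av}|A^{>R}|^2\le C\ell/R^2,\tag{4.4}$$
with $C$ independent of $R$.

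Put $v=\sum_jA_j^{>R}e_j$. Then
$$\sum_xv_x\partial_xH=A^{>R}\cdot Y,\qquad\|v\|^2\le N^2R^{-2}|A^{>R}|^2 .$$
Since $A$ is a Lipschitz function of $X$,
$$|\partial_xv_x|\le C\Big(\sum_{j\text{ slow}}e_j(x)^2\Big)^{1/2}\Big(\sum_{j\text{ slow}}\omega_j^2e_j(x)^2\Big)^{1/2}\le\frac{C\Gamma^d}n .$$
Hence $|D_xv_x|\le C\Gamma^dw_x/n$. On the set of Lemma 4.5(a), the current $J_x=(E_xv_x)\,\partial_xH$ therefore satisfies
$$\sum_xJ_x\ge\tfrac12|A^{>R}|^2-\tfrac12|Y-A|^2-C\Gamma^d,\qquad Q(J)\le CN^2R^{-2}|A^{>R}|^2+C\Gamma^{2d}.$$
Apply (4.2) with $t=T$ and $\theta=\beta R^2/N^2$. Using (4.3), we get
$$\beta R^2\big(\tfrac12-C\beta\big)\operatorname{Av}|A^{>R}|^2\le3\ell .$$
A small constant $\beta$ gives (4.4).

Now fix $j$ and $R'\ge|j|$. Since $X=\nabla\psi(A)$, Proposition 4.2 shows that
$$|A_j-\kappa X_j|\le o(\sqrt\ell)+C|A^{>R'}|$$
whenever $|X|^2\le C\ell$. Take $R'$ large and use (4.3) and (4.4). For each fixed $j$ and $\varepsilon$, we typically have
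$$\operatorname{Av}|Y_j-\kappa X_j|\le\varepsilon\sqrt\ell.\tag{4.5}$$

**Step 2: evolution of one mode.** Fix $j$, and take $g$ and $(r_x)$ from Proposition 4.3. The function $h=\omega_je_j$ vanishes on the boundary and satisfies
$$|h|\le CN^{-1}n^{-1/2},\qquad|\nabla h|\le CN^{-2}n^{-1/2}.$$
Remove from $\Lambda$ a boundary layer of fixed width, larger than the ranges of $g$ and $(r_x)$, and call the rest $\Lambda'$. Define
$$G=X_j+\sum_{z\in\Lambda'}h(z)\big(\tau_zg-\mu(\tau_zg)\big).$$
The function $G-X_j$ is centered and $O(1/N)$-Lipschitz. Thus it is typically $o(\sqrt\ell)$ throughout $[0,T]$.

By Proposition 4.3, $LG=-m\omega_jY_j+\sum_yJ_y$, where $J$ is the current
$$J_y=\sum_{x:\,y-x\in\Lambda'}h(y-x)\,\tau_{y-x}r_x+\mathbf 1_{y\notin\Lambda'}\,h(y)\big(m\,\partial_yH-D_y\phi_y\big).$$
The difference $J_y-h(y)\tau_y\bar r$ is at most $O(N^{-2}n^{-1/2})$ times the sum of the $w_z$ over a fixed neighborhood of $y$. Apply Lemma 4.5 with $q^2=\bar r^2+E_0\bar r^2$. Typically $Q(J)\le C_j\varepsilon^2N^{-2}$ throughout $[0,T]$, with $C_j$ independent of $\varepsilon$.

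Let $\lambda=m\kappa\omega_j$ and fix $t\le T$. Dynkin's formula gives
$$G(\phi_t)-e^{-\lambda t}G(\phi_0)=\int_0^te^{-\lambda(t-s)}\Big(m\omega_j(\kappa X_j-Y_j)+\lambda(G-X_j)+\sum_yJ_y\Big)ds+\mathcal M ,$$
where $\mathcal M$ is the martingale term. We bound the terms in turn.

- The first two terms of the integral contribute at most $C_j\varepsilon\sqrt\ell$, by (4.5) and the bound on $G-X_j$.
- The third obeys the same bound, by (4.2) with $\theta(s)=\pm\varepsilon^{-1}\sqrt\ell\,e^{-\lambda(t-s)}$.
- Since $|\partial_xG|\le CN^{-1}n^{-1/2}$, we have $\mathbb E\mathcal M^2\le Cn^{-1}\,\mathbb E\operatorname{Av}\sum_xw_x^2$. This is bounded, by Talagrand's inequality. So typically $|\mathcal M|\le\varepsilon\sqrt\ell$.

As $\varepsilon$ is arbitrary, we conclude that typically
$$|X_j(\phi_t)-e^{-m\kappa\omega_jt}X_j(\phi_0)|\le\varepsilon\sqrt\ell,\tag{4.6}$$
with a failure probability bounded uniformly in $t\le T$. Since $e^{-m\kappa\omega_jT}\to\rho_j$, this gives (2.2) with $\ell$ in place of $\ell_0$.

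**Step 3: the density.** For $t\le T$ we have $\mathbb E[f_T(\phi_T)/f_t(\phi_t)]\le1$. Hence $\mathbb E(\log f_T(\phi_T)-\log f_t(\phi_t))_+\le1$. Average over $t$ and use Proposition 4.1 to obtain
$$\mathbb E\big(\log f_T(\phi_T)-c_+\operatorname{Av}|X|^2\big)_+\le C\ell/\Gamma .$$
So typically $\log f_T(\phi_T)\le c_+\operatorname{Av}|X|^2+\ell/R^2$.

By (4.1), $|X|\le C(|X^{\le R}|+|A^{>R}|)$. By Fubini's theorem and Markov's inequality, (4.6) typically holds for all $|j|\le R$ outside any prescribed fraction of the times in $[0,T]$. At the exceptional times we use $|X|^2\le C\ell$. Together with (4.4), this gives
$$\operatorname{Av}|X|^2\le C\big(|X^{\le R}(\phi_0)|^2+\ell/R^2\big),$$
with $C$ independent of $R$. This is (2.3) with $\ell$ in place of $\ell_0$.

**Step 4: general densities.** Cover $\{\ell_0\le n/M\}$ by the $O(\log N)$ sets
$$\Omega_i=\{2^iM\le\ell_0<2^{i+1}M\},\qquad 2^iM\le n/M,$$
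and discard those of probability less than $1/\Gamma$. Conditioned on a remaining $\Omega_i$, the initial law has a density $f_0^i\le e^\ell$ with $\ell=2^{i+2}M\le4\ell_0$. Steps 1–3 apply to it. Finally,
$$\mathbb P\big(\Omega_i,\ f_T(\phi_T)>\Gamma f_T^i(\phi_T)\big)\le\mu\big(f_T^i\,\mathbf 1_{f_T^i<f_T/\Gamma}\big)\le1/\Gamma,$$
and $\log\Gamma=o(M)$, so we may replace $f_T^i$ by $f_T$ in (2.3). The total failure probability is $O(\log N/\Gamma)$. ∎

## 5. Proof of Proposition 4.1

We condition on a noisy observation of the slow modes. This combines the two-scale decomposition of entropy [GOVW] with Gaussian localization [CE].

Let $y=X+\Gamma^{-1/2}\mathcal N$, where $\mathcal N$ is an independent standard Gaussian vector in $\mathbb R^K$. Let $p$ and $q$ be the densities of $y$ under $\mu$ and $\nu$. Let $\mu_y$ and $\nu_y$ be the conditional laws of $\phi$. Then
$$\mu_y\propto e^{-H-\frac\Gamma2|X-y|^2},\qquad\frac{d\nu_y}{d\mu_y}=\frac{p(y)}{q(y)}\,f .\tag{5.1}$$

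For the standard Euclidean norm, the Hessian of the potential of $\mu_y$ lies between $c\Gamma/N^2$ and $C$. Indeed, the penalty provides the lower bound on the slow modes, and $H$ provides it on the others. Apply (2.4) to $\mu_y$ and integrate against $p$. By Jensen's inequality, removing the conditioning on $y$ increases each term on the right. Hence
$$\int q(y)\,\nu_y\Big(\log\frac{d\nu_y}{d\mu_y}\Big)dy\le\frac{CN^2}\Gamma I(f).\tag{5.2}$$

Next let $\bar x=\mu_y(X)$ and $a=\Gamma(y-\bar x)$. Then $\mu_y\propto e^{-\frac\Gamma2|X-\bar x|^2}\mu^a$. The Fisher information of $\mu_y$ relative to $\mu^a$ is
$$\Gamma^2\mu_y(|X-\bar x|^2)\le C\Gamma^2K .$$
The logarithmic Sobolev and Talagrand inequalities give $W_2^2(\mu_y,\mu^a)\le C\Gamma^{d+1}$. Combined with (5.2) and Talagrand's inequality for $\mu_y$, this proves the first assertion.

Under $\mu^a$, Poincaré's inequality gives $\mu^a(|Y-a|^2)\le CK$ and
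$$\mu^a(|A-a|^2)\le C\mu^a(|X-\nabla\psi(a)|^2)\le CK .$$
Thus $\bar\nu(|Y-A|^2)\le CK$. The second assertion follows because $Y-A$ is Lipschitz.

For the last assertion, note that $q\le(\Gamma/2\pi)^{K/2}$. In the integral defining $p(y)$, translate $\phi$ by $\sum_jy_je_j$. The bound $V''\le c_+$ and Jensen's inequality give
$$(2\pi/\Gamma)^{K/2}p(y)\ge e^{-c_+|y|^2/2}\,\mu\big(e^{-y\cdot Y-\Gamma|X|^2/2}\big)\ge e^{-c_+|y|^2/2-C\Gamma K}.$$
By (5.1),
$$\log f\le\log\frac{d\nu_y}{d\mu_y}+c_+|X|^2+\frac{c_+|\mathcal N|^2}\Gamma+C\Gamma K .$$
The expected positive part of a log-density exceeds its expectation by at most one. So (5.2) completes the proof. ∎

## 6. Proof of Proposition 4.2

We first show that covariances depend continuously on $a/\sqrt n$, uniformly in $N$. We then identify their limit from the large deviation principle.

### 6.1. Continuity in the tilt

We claim that there is $\gamma>0$ such that, for fixed $i,j$,
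$$|\partial_i\partial_j\psi(a)-\partial_i\partial_j\psi(0)|\le C(|a|^2/n)^\gamma .\tag{6.1}$$

Let $\varphi_t$ and $\varphi_t'$ be stationary Langevin diffusions for $\mu$ and $\mu^a$, driven by the same Brownian motion. Write $[F]=\limsup_{t\to\infty}t^{-1}\int_0^t\mathbb EF_s\,ds$. The difference $u=\varphi'-\varphi$ satisfies
$$\tfrac12\partial_t\|u\|^2\le-c_-\|\nabla u\|^2+|a|\,\|\nabla u\|,$$
so $[\|\nabla u\|^2]\le C|a|^2$.

Put $\alpha=V''(\nabla\varphi)$, and let $U$ solve
$$\partial_tU=-\nabla^*(\alpha\nabla U)+\nabla^*\nabla e_j,\qquad U_0=0 .$$
Define $\alpha'$ and $U'$ similarly from $\varphi'$. The Helffer–Sjöstrand representation [NS, GOS] states that
$$\operatorname{Cov}_\mu(X_i,X_j)=\lim_{t\to\infty}\mathbb E\langle\nabla e_i,\nabla U_t\rangle,$$
and likewise for $\mu^a$ and $U'$. The energy estimate for $U-U'$ gives
$$\big[\|\nabla(U-U')\|^2\big]\le C\big[\|(\alpha-\alpha')\nabla U\|^2\big].\tag{6.2}$$

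We bound the right-hand side by Meyers' perturbation argument [Me]. The causal operator
$$\mathcal T=c_+\nabla(\partial_t+c_+\nabla^*\nabla)^{-1}\nabla^*$$
has norm at most one on space-time $L^2$. It is bounded on $L^4$ uniformly in $N$. Indeed, odd reflection turns it into a Fourier multiplier on $\mathbb R\times(\mathbb Z/2N\mathbb Z)^d$ with entries
$$\frac{c_+(e^{\mathrm ik_l}-1)(e^{-\mathrm ik_{l'}}-1)}{\mathrm i\tau+c_+\sum_r|e^{\mathrm ik_r}-1|^2},$$
to which the Marcinkiewicz multiplier theorem and transference apply. By interpolation, $(1-c_-/c_+)\|\mathcal T\|_{p\to p}\le1-c$ for all $p>2$ close enough to $2$.

Since $\nabla U=\mathcal T\big((1-\alpha/c_+)\nabla U+\nabla e_j/c_+\big)$, we deduce
$$[\|\nabla U\|_p^p]\le C\|\nabla e_j\|_p^p\le Cn^{1-p/2}.$$
Let $2/p+2/p'=1$. For $p$ close to $2$, boundedness and Hölder continuity of $V''$ give $|\alpha-\alpha'|^{p'}\le C|\nabla u|^2$. By Hölder's inequality, (6.2) is at most $C(|a|^2/n)^{2/p'}$. This proves (6.1).

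### 6.2. Identification of the limit

Fix a finitely supported vector $a$. Let $u=\sum_ja_ju_j$, where the $u_j$ are the sine modes on $(0,1)^d$ with $\int|\nabla u_j|^2=1$.

The variable $n^{-1/2}a\cdot X$ is the integral of the rescaled profile against $-\Delta u$, up to a linear functional with Lipschitz constant $o(n^{-1/2})$. By Gaussian concentration, this error is negligible at speed $n$, and the moment condition in Varadhan's lemma holds. Therefore, for $s>0$,
$$\lim_{N\to\infty}\frac{\psi(s\sqrt n\,a)}n=\sup_{h\in H_0^1}\int\big(s\nabla u\cdot\nabla h-\sigma(\nabla h)\big).$$

As $s\to0$, the right-hand side equals $s^2|a|^2/(2\kappa)+o(s^2)$. For the lower bound take $h=su/\kappa$. For the upper bound use $\int\sigma^*(s\nabla u)$, where $\sigma^*$ is the Legendre transform.

On the other hand, (6.1) gives, uniformly in $N$,
$$\frac{\psi(s\sqrt n\,a)}n=\frac{s^2}2\operatorname{Var}_\mu(a\cdot X)+O(s^{2+2\gamma}).$$
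Hence $\operatorname{Var}_\mu(a\cdot X)\to|a|^2/\kappa$. Polarization and (6.1) finish the proof. ∎

## 7. Proof of Proposition 4.3

We follow the non-gradient method of Varadhan [Va] and Quastel [Qu]. The use of conditional expectations on nested boxes comes from that method; see also [GGM]. Here correlations decay only polynomially, and convexity takes the place of the usual independence or mixing assumptions.

In this section, norms and scalar products of random variables are those of $L^2(\mu_\infty)$.

### 7.1. Reduction to a Liouville property

Let $\mathcal K=\{\xi\in L^2(\mu_\infty):E_0\xi=0\}$. We consider two subspaces.

- $\mathcal X$ consists of the functions $\sum_x\tau_{-x}D_xg$, with $g$ Lipschitz and local.
- $\mathcal Y$ consists of the functions $\sum_x\tau_{-x}r_x$, where $(r_x)$ is a finitely supported tame current with $\sum_xr_x=0$.

**Lemma 7.1.** *If $\xi\in\mathcal K$ is orthogonal to $\mathcal X$, to $\mathcal Y$ and to $\partial_0H$, then $\xi=0$.*

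*Proof of Proposition 4.3.* By the lemma, $D_0\phi_0-m'\partial_0H\in\overline{\mathcal X+\mathcal Y}$ for some real $m'$. Choose $g$, and a tame current $(r_x')$ with zero sum, such that
$$\Big\|-D_0\phi_0+m'\partial_0H-\sum_x\tau_{-x}D_xg+\sum_x\tau_{-x}r_x'\Big\|\le\varepsilon .$$
Then $r_x=\mathbf 1_{x=0}(m'\partial_0H-D_0\phi_0)-D_xg+r_x'$ has the required properties, with $m'$ in place of $m$.

To identify $m'$, consider a function $\xi=D_0\phi_0+\sum_xD_0\tau_xg$. For any finite set $B$ there is a local function $u$ with $\tau_x\xi=D_xu$ for all $x\in B$. Thus, for a current supported in $B$,
$$\Big\langle\xi,\sum_x\tau_{-x}r_x\Big\rangle=\Big\langle u,\sum_xr_x\Big\rangle,$$
and so $\xi\perp\mathcal Y$. Integration by parts gives $\langle\xi,\partial_0H\rangle=1+\mu_\infty(\sum_x\partial_xg)=1$.

Both properties pass to the projection $\xi^*$ of $D_0\phi_0$ on $\mathcal X^\perp$. Therefore
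$$m'=\langle\xi^*,D_0\phi_0\rangle=\|\xi^*\|^2=m .$$
Since $\langle\xi^*,\partial_0H\rangle=1$, we also have $m>0$. ∎

### 7.2. A variance inequality

For a box $B$, let $E_B$ be the conditional expectation given the configuration outside $B$. Let $L_B=-\sum_{x\in B}D_x$, and let $\mathsf G_B$ be the Dirichlet Green matrix of $B$. The next lemma is a variant of the $H^{-1}$ inequality of Barthe and Klartag [BK], proved by the same duality.

**Lemma 7.2.** *Let $u\in L^2$ satisfy $E_Bu=0$, and set $b_x=E_x(u\,\partial_xH)$. Then, with $C$ independent of $B$,*
$$\|u\|^2\le C\mu_\infty(b\cdot\mathsf G_Bb)+C\sum_{x\in B}\|D_xu\|^2 .$$

*Proof.* Work conditionally on the outside of $B$. Put $\partial_x^*=-\partial_x+\partial_xH$. The functions $\mathcal Av=\sum_x\partial_x^*\partial_xv$, with $v\in C_c^\infty(\mathbb R^B)$, are dense among centered square-integrable functions. Bochner's identity gives
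$$\|\mathcal Av\|^2\ge\sum_x\|\partial_x^2v\|^2+c_-E_B(\partial v\cdot\mathsf G_B^{-1}\partial v).$$
Splitting $\partial_xv=E_x\partial_xv+D_x\partial_xv$, we find
$$\langle u,\partial_x^*\partial_xv\rangle=\langle b_x,\partial_xv\rangle+\langle D_xu,\partial_x^*D_x\partial_xv\rangle .$$
If $E_xh=0$, the one-dimensional Poincaré inequality gives
$$\|\partial_x^*h\|^2=\|\partial_xh\|^2+E_B(h^2\partial_x^2H)\le C\|\partial_xh\|^2 .$$
Apply this to $h=D_x\partial_xv$ and sum over $x$. By Cauchy–Schwarz,
$$\langle u,\mathcal Av\rangle\le C\Big(E_B(b\cdot\mathsf G_Bb)+\sum_x\|D_xu\|^2\Big)^{1/2}\|\mathcal Av\|,$$
which proves the lemma. ∎

Since $\|b_x\|\le C\|D_xu\|$, the lemma also shows that $-L_B$ has a bounded inverse on $\{E_Bu=0\}$.

### 7.3. Proof of Lemma 7.1

Write $\xi_x=\tau_x\xi$ and $B_s=\{-s,\dots,s\}^d$. Let $\mathcal F_s$ be generated by the gradients inside $B_s$. For $x\in B_{s-1}$, the self-adjoint operator $E_x$ preserves $L^2(\mathcal F_s)$, so it commutes with conditioning on $\mathcal F_s$. Take $k$ large, and set $B=B_{2k}$ and $\mathcal F=\mathcal F_{2k+1}$.

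**Step 1: a potential.** Define $u=(-L_B)^{-1}\sum_{x\in B}\mu_\infty(\xi_x\mid\mathcal F)$. We claim that
$$D_xu=\mu_\infty(\xi_x\mid\mathcal F),\qquad x\in B.\tag{7.1}$$
Let $(h_x)_{x\in B}$ be a current of Lipschitz $\mathcal F$-measurable functions. By Lemma A.1, the functions
$$r_x=h_x-D_x(-L_B)^{-1}\sum_yh_y$$
form a tame current, and their sum is zero. Since $\xi\perp\mathcal Y$,
$$0=\sum_x\langle\xi_x,r_x\rangle=\sum_x\big\langle\mu_\infty(\xi_x\mid\mathcal F)-D_xu,\ h_x\big\rangle .$$
Such currents are dense among the square-integrable $\mathcal F$-measurable currents on $B$. This proves (7.1).

**Step 2: the potential is small.** The field $\beta_x=E_x(\xi_x\partial_xH)$ is stationary and square integrable. It is centered because $\xi\perp\partial_0H$. By (7.1), $E_x(u\,\partial_xH)=\mu_\infty(\beta_x\mid\mathcal F)$. Lemma 7.2 and Jensen's inequality give
$$\|u\|^2\le C\mu_\infty(\beta\cdot\mathsf G_B\beta)+Ck^d .$$

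Expand $\beta$ in the orthonormal sine basis of $B$. By the mean ergodic theorem, each fixed coefficient has second moment $o(k^d)$. The sum of all the second moments is $O(k^d)$. The eigenvalue of $\mathsf G_B$ on mode $j$ is at most $Ck^2/|j|^2$. Hence $\|u\|^2=o(k^{d+2})$.

The sequence $u_s=\mu_\infty(u\mid\mathcal F_s)$ is a martingale. So there is $s\in[k,2k]$ for which $W=u_{s+1}-u_s$ satisfies
$$\|W\|^2=o(k^{d+1}).\tag{7.2}$$

**Step 3: the boundary terms.** Let $S=B_s\setminus B_{s-1}$. We claim that
$$\sum_{x\in S}\|D_xu_s\|^2\le Ck^{d-1}\|\xi\|^2+C\|W\|^2.\tag{7.3}$$

Fix the height at the origin to be zero. For $x\in S$, let $\phi'$ be obtained from $\phi$ by resampling at $x$. Let $\mathcal G_x$ be generated by $\phi|_{B_s}$ and $\phi_x'$, and set $g_x=\mathbb E(W(\phi)\mid\mathcal G_x)$.

The pair $(\phi,\phi')$ is exchangeable, and $\mathcal G_x$ is invariant under the exchange. The variable $u_s(\phi)-u_s(\phi')$ is $\mathcal G_x$-measurable. Write $u_s=u_{s+1}-W$ and condition on $\mathcal G_x$. Using (7.1), we obtain
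$$\sqrt2\,\|D_xu_s\|\le\sqrt2\,\|D_xu_{s+1}\|+2\|g_x\|\le\sqrt2\,\|\xi\|+2\|g_x\| .$$
It remains to prove that $\sum_x\|g_x\|^2\le C\|W\|^2$.

Set $\bar g_x=\mathbb E(g_x\mid\phi)$. As $\mu_\infty(W\mid\mathcal F_s)=0$,
$$\sum_x\|g_x\|^2=\Big\langle W,\sum_x\bar g_x\Big\rangle\le\|W\|\ \Big(\mathbb E\operatorname{Var}\Big(\sum_x\bar g_x\,\Big|\,\mathcal F_s\Big)\Big)^{1/2}.\tag{7.4}$$
Given $\mathcal F_s$, the function $\bar g_x$ depends only on the gradients along the edges from $x$ to sites $y\notin B_s$. These edges are different for different $x$. The derivative along such an edge is the covariance, over $\phi_x'$, of $g_x$ and $V'(\phi_x'-\phi_y)$. Its square is at most $C\,\mathbb E(g_x^2\mid\phi)$.

The law of the gradients inside $B_{s+1}$ is uniformly log-concave with constant $c_-$. This holds on large tori by Prékopa's theorem, and passes to the weak limit. It is preserved by conditioning on $\mathcal F_s$. By Poincaré's inequality, the expected variance in (7.4) is at most $C\sum_x\|g_x\|^2$. This proves (7.3).

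**Step 4: conclusion.** Since $\xi\perp\mathcal X$, we have $\sum_x\langle\xi_x,D_xg\rangle=0$ for all Lipschitz local $g$. By density, this holds for $g=u_s$. Now $D_xu_s=\mu_\infty(\xi_x\mid\mathcal F_s)$ for $x\in B_{s-1}$, and $D_xu_s=0$ for $x\notin B_s$. By (7.2) and (7.3),
$$\sum_{x\in B_{s-1}}\|\mu_\infty(\xi_x\mid\mathcal F_s)\|^2\le|S|^{1/2}\|\xi\|\Big(\sum_{x\in S}\|D_xu_s\|^2\Big)^{1/2}=o(k^d).$$
For each fixed $r\ge1$, the left-hand side is at least $|B_{s-r}|\,\|\mu_\infty(\xi\mid\mathcal F_r)\|^2$. Letting $k\to\infty$ and then $r\to\infty$ gives $\xi=0$. ∎

## Appendix: Proofs of technical statements

### A.1. The quantile coupling

Couple copies of the dynamics by using the same clocks and the same quantile at each update.

**Lemma A.1.** *Under this coupling, the supremum distance between two copies is nonincreasing. Each $E_x$ preserves Lipschitz local functions and tame functions. If $B$ is a box and $h$ is a Lipschitz local function with $E_Bh=0$, then $(-L_B)^{-1}h$ is tame.*

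*Proof.* Let $z$ be a fixed quantile of the conditional law at $x$. For $y\sim x$, the derivative $\partial z/\partial\phi_y$ is the conditional covariance of $\mathbf 1_{\phi_x>z}$ and $V'(\phi_x-\phi_y)$, divided by the conditional density at $z$.

Increasing functions of one variable are positively correlated, so any two of these derivatives have ratio at most $c_+/c_-$. Their sum is one, by invariance under a common shift of the heights. Thus an update replaces the difference between two copies at $x$ by a convex combination of the neighboring differences, with weights at least $c_-/(2dc_+)$. The first two assertions follow.

Now consider two copies which agree outside $B$. A lexicographic sweep of $B$ contracts their distance by a fixed factor, and occurs with positive probability in each unit of time. Compare $\phi$ with a copy resampled inside $B$. With constants depending on $B$ and $h$,
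$$|e^{tL_B}h|\le Ce^{-ct}\sum_{x\in B}w_x .$$
Each $e^{tL_B}h$ is continuous and depends on a fixed finite set of gradients. Integrating over $t$ proves the last assertion. ∎

### A.2. Proof of Lemma 3.1

Condition on the event, of probability $1-o(1)$, that every clock rings before time $N$. Compare the process with a stationary copy, which stays stationary given the clocks. Lemma A.1 gives $\mathbb E\|\phi_t\|_\infty^2\le CN^2$ for all $t$. Hence
$$\mathbb EH(\phi_t)\le CnN^2,\qquad\mathbb E|X(\phi_t)|^2\le C\Gamma n .$$

Given the clocks and the past, the last update of a site before time $N$ has a Lebesgue density bounded by $C$. So the configuration at time $N$ has Lebesgue density at most $C^n$. Integrating along a spanning forest shows that $Z\le C^n$. It follows that $\operatorname{Ent}f_N\le CnN^2$.

For $t\geq N$, Proposition 4.1 gives
$$\operatorname{Ent}f_t\le CN^2\Gamma^{-1}I(f_t)+C\Gamma n .$$
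By (2.5), $\operatorname{Ent}f_{N+T}\le C\Gamma n+Ce^{-c\Gamma}nN^2\le C\Gamma n$. A further time $CN^2\log M$ reduces the entropy to $n/M^3$. ∎

### A.3. Proof of Lemma 4.4

For bounded $g$, the identity $E_xJ_x=0$ gives
$$\mu(J_xg^2)=\mu\big(D_xg\cdot J_x(g+E_xg)\big)\le\mu\big((D_xg)^2\big)+\tfrac12\mu\big(g^2(J_x^2+E_xJ_x^2)\big).$$
The potential $W=\sum_xJ_x-Q(J)$ is bounded above, and summing over $x$ shows that $L+W\le0$ on $L^2(\mu)$. The corresponding Feynman–Kac semigroup is therefore a contraction. Applying this to multiples of $J$ proves the lemma for piecewise constant $\theta$. Fatou's lemma gives the general case. ∎

### A.4. Proof of Lemma 4.5

(a) The function $(\sum_xw_x^2)^{1/2}$ is $C$-Lipschitz and has mean at most $C\sqrt n$. Gaussian concentration gives the first bound.

A unit vector $v$ in the span of the slow modes satisfies $\|v\|_\infty^2\le2^dK/n$. Thus $(\sum_xv_x^2w_x^2)^{1/2}$ has bounded mean and is $C\sqrt{K/n}$-Lipschitz. Concentration and a union bound over a $\frac12$-net of the unit sphere, of size at most $5^K$, give the second bound.

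(b) Consider the gradient field under $\mu$, seen from a uniform point of $\Lambda$. These laws are tight, and each limit point is a shift-invariant gradient Gibbs measure with finite second moments.

By Poincaré's inequality, the average gradient over a box $B$ has second moment at most $C/|B|$. So almost every ergodic component of a limit point has mean zero, and equals $\mu_\infty$ by [FS]. Uniform integrability now gives
$$\mu\Big(n^{-1}\sum_x\tau_xq^2\Big)\to\mu_\infty(q^2).$$

If $q$ is Lipschitz, then $(n^{-1}\sum_x\tau_xq^2)^{1/2}$ is $Cn^{-1/2}$-Lipschitz, and concentration proves the claim. A general tame $q$ is the decreasing limit, as $k\to\infty$, of its Lipschitz majorants $\sup_{\eta'}\{q(\eta')-k|\eta-\eta'|\}$. The claim follows by dominated convergence. ∎

## References

[ALZ] F. Ascolani, H. Lavenant and G. Zanella. Entropy contraction of the Gibbs sampler under log-concavity. arXiv:2410.00858.

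[AW] S. Armstrong and W. Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. *Comm. Pure Appl. Math.* 75 (2022).

[BGL] D. Bakry, I. Gentil and M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.

[BK] F. Barthe and B. Klartag. Spectral gaps, symmetries and log-concave perturbations. *Bull. Hellenic Math. Soc.* 64 (2020).

[Br] A. Bristiel. Mixing profile for Glauber dynamics of the discrete Gaussian free field starting from super-harmonic functions. arXiv:2609.27689.

[CE] Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. *Proc. FOCS* (2022).

[CLL] P. Caputo, C. Labbé and H. Lacoin. Spectral gap and cutoff phenomenon for the Gibbs sampler of $\nabla\varphi$ interfaces with convex potential. *Ann. Inst. Henri Poincaré Probab. Stat.* 58 (2022).

[DGI] J.-D. Deuschel, G. Giacomin and D. Ioffe. Large deviations and concentration properties for $\nabla\varphi$ interface models. *Probab. Theory Related Fields* 117 (2000).

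[FS] T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model. *Comm. Math. Phys.* 185 (1997).

[GG] S. Ganguly and R. Gheissari. Cutoff for the Glauber dynamics of the lattice free field. *Probab. Math. Phys.* 4 (2023).

[GGM] A. Giunti, C. Gu and J.-C. Mourrat. Quantitative homogenization of interacting particle systems. *Ann. Probab.* 50 (2022).

[GOS] G. Giacomin, S. Olla and H. Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. *Ann. Probab.* 29 (2001).

[GOVW] N. Grunewald, F. Otto, C. Villani and M. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. *Ann. Inst. Henri Poincaré Probab. Stat.* 45 (2009).

[La] H. Lacoin. The cutoff profile for the simple exclusion process on the circle. *Ann. Probab.* 44 (2016), 3399–3430.

[Me] N. G. Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. *Ann. Scuola Norm. Sup. Pisa* 17 (1963).

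[NS] A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. *Comm. Math. Phys.* 183 (1997).

[Qu] J. Quastel. Diffusion of color in the simple exclusion process. *Comm. Pure Appl. Math.* 45 (1992).

[Sa] J. Salez. Cutoff for non-negatively curved diffusions. arXiv:2501.01304.

[Sp] H. Spohn. Interface motion in models with stochastic dynamics. *J. Stat. Phys.* 71 (1993).

[Va] S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In *Asymptotic Problems in Probability Theory*, Pitman Res. Notes Math. Ser. 283 (1993).
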